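\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ord}{ord}
\allowdisplaybreaks

\title{Strong unique continuation for every Osgood modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\divv(A\nabla u)=0$ has the strong unique continuation property whenever the modulus of continuity $\omega$ of $A$ satisfies $\int_0^1\omega(t)^{-1}dt=\infty$. This removes the additional hypotheses in a theorem of Jeznach, and by Mandache's examples it characterizes the admissible moduli in dimensions $n\ge3$. We also bound the vanishing order explicitly, and show that the gauge appearing in the bound is optimal for every Osgood modulus. Strong unique continuation persists if $A$ has a scalar factor and an antisymmetric part whose modulus is only $\sqrt\omega$.
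\end{abstract}

\maketitle

\section{Introduction}

Let $u$ solve a linear elliptic equation in a connected open set $\Omega\subset\R^n$. Its \emph{vanishing order} $\ord_xu$ at $x$ is the supremum of the numbers $N\ge0$ for which $r^{-2N}\fint_{B_r(x)}u^2\to0$ as $r\to0$. The equation has the \emph{strong unique continuation property} if $u\equiv0$ is the only solution with infinite vanishing order at some point. It has the \emph{weak} one if $u\equiv0$ is the only solution that vanishes on a nonempty open set. This article determines how much continuity of the symmetric, uniformly elliptic matrix $A$ is needed for strong unique continuation for
\begin{equation}\label{eqn:op}
\divv(A\nabla u)=0\quad\text{in }B_1\subset\R^n .
\end{equation}

In the plane no continuity is needed \cite{BN55,Sch98}. For $n\ge3$, Lipschitz continuity is enough \cite{AKS62,Hor83,GL86} and H\"older continuity is not \cite{Pli63,Mil74}. Mandache \cite{Man98} showed that even the weak property can fail for any modulus of continuity $\omega$ that violates the \emph{Osgood condition}
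\begin{equation}\label{eqn:osgood}
\int_0^1\frac{dt}{\omega(t)}=\infty .
\end{equation}
In the positive direction, Tarama \cite{Tar97} proved uniqueness in the Cauchy problem for a class of non-Lipschitz moduli. The closest earlier result is due to Jeznach \cite[Theorem 1.1]{Jez25}. He bounds the vanishing order of solutions of \eqref{eqn:op} in terms of their Almgren frequency in $B_1$, assuming \eqref{eqn:osgood} and that $\phi(t)=\omega(t)/t$ satisfies
\begin{equation}\label{eqn:extra}
\phi(st)\le C\phi(s)g(t),\qquad g(t)\le Cg(\gamma t)\quad(1/2<\gamma<1)
\end{equation}
for all small $s,t$ and some $g\in L^1(0,1)$. This covers log-Lipschitz coefficients.

Condition \eqref{eqn:extra} is a real restriction. Fixing $s$ shows that it implies the Dini condition $\int_0^1\omega(t)t^{-1}dt<\infty$, whereas an Osgood modulus need not be Dini. For example, let $\omega$ be alternately proportional to $t$ and constant on a sequence of intervals shrinking to $0$. Make each interval of the first kind contribute $1$ to the Osgood integral, and each interval of the second kind contribute $1$ to the Dini integral.

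We show that \eqref{eqn:osgood} alone is sufficient, and we find the optimal form of the bound. By a \emph{modulus} we mean a continuous nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega=1$ on $[1,\infty)$, such that $\phi(t)=\omega(t)/t$ is nonincreasing. Every nonzero concave modulus of continuity on $[0,1]$ is a multiple of one of these. Define a gauge $\Theta$ and the \emph{doubling index} $N_u$ by
\[
\Theta(s)=\int_{1/s}^1\frac{dt}{\omega(t)}\quad(s\ge1),\qquad
N_u(r)=1+\log\frac{\|u\|_{L^2(B_r)}}{\|u\|_{L^2(B_{r/2})}} .
\]
Thus $\omega$ is Osgood exactly when $\Theta$ is unbounded.

\begin{thm}\label{thm:main}
Let $\omega$ be an Osgood modulus. Let $A$ be symmetric and uniformly elliptic with constant $\lambda$, with $A(0)=I$ and $|A(x)-A(y)|\le L\omega(|x-y|)$. If $u\in H^1(B_1)$ solves \eqref{eqn:op} and $u\not\equiv0$, then $N_u(1)<\infty$ and
\begin{equation}\label{eqn:main}
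\Theta(N_u(r))\le\Theta(N_u(1))+C\qquad\text{for all }0<r\le1,
\end{equation}
where $C$ depends only on $n$, $\lambda$ and $L$. In particular $\ord_0u<\infty$, and $\Theta(\max\{1,\ord_0u\})\le\Theta(N_u(1))+C$.
\end{thm}

The index $N_u(1)$ is controlled by the Almgren frequency (Lemma \ref{lem:almgren}), so this contains \cite[Theorem 1.1]{Jez25}. Together with \cite{Man98}, it shows that for $n\ge3$ \emph{strong unique continuation holds for all matrices with modulus $\omega$ if and only if $\omega$ is Osgood}. Our second result shows that $\Theta$ is the right gauge for every such $\omega$.

\begin{thm}\label{thm:sharp}
Let $n\ge3$ and let $\omega$ be an Osgood modulus. There are absolute constants $\lambda,L,c>0$ and a number $N_*=N_*(n,\omega)$ with the following property. Whenever $N_*\le N\le M$ and
\[
\Theta(M^{1/3})\le\Theta(N^{1/3})+c,
\]
there are $A$ and $u$ as in Theorem \ref{thm:main} with $N_u(1)\le N$ and $\ord_0u\ge M$.

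Consequently, if a nondecreasing function $\widetilde\Theta:[1,\infty)\to\R$ satisfies $\widetilde\Theta(\ord_0u)\le\widetilde\Theta(N_u(1))+\widetilde C$ for all these solutions, then $\widetilde\Theta\le C'(1+\Theta)$ for some constant $C'$.
\end{thm}

For instance, let $\omega(t)=t\log^p(e/t)$ with $0<p\le1$, and let $N$ be large. Then the largest vanishing order compatible with $N_u(1)\le N$ lies between $Ne^{c\log^pN}$ and $Ne^{C\log^pN}$. For log-Lipschitz coefficients it is polynomial in $N$, but not linear as in the Lipschitz case.

The proof of Theorem \ref{thm:main} needs only half as much regularity from a scalar factor or an antisymmetric part, and it allows lower order terms. Consider
\begin{equation}\label{eqn:gen}
\divv(A\nabla u)+W\cdot\nabla u+Vu=0,\qquad A=aG+K,
\end{equation}
with real coefficients such that
\begin{equation}\label{eqn:struct}
\begin{gathered}
G\text{ is symmetric and uniformly elliptic with constant }\lambda,\\
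\lambda\le a\le\lambda^{-1},\qquad K^T=-K,\qquad |K|,|W|,|V|\le L .
\end{gathered}
\end{equation}

\begin{thm}\label{thm:gen}
Suppose that \eqref{eqn:struct} holds in a connected open set $\Omega\subset\R^n$, and that
\[
|G(x)-G(y)|+|a(x)-a(y)|^2+|K(x)-K(y)|^2\le L\omega(|x-y|)
\]
for an Osgood modulus $\omega$. Then \eqref{eqn:gen} has the strong unique continuation property. Moreover, each solution $u\not\equiv0$ in $H^1_{\mathrm{loc}}(\Omega)$ satisfies $\|u\|_{L^2(B_{2r}(x))}\le C_u\|u\|_{L^2(B_r(x))}$, uniformly for $x$ in a compact subset of $\Omega$ and small $r$.
\end{thm}

The case $G=I$, $K=W=V=0$, $\omega(t)=t$ of the first assertion is the recent theorem of Liu \cite[Theorem 1.2]{Liu26} on scalar conductivities in $C^{0,1/2}$. Theorem \ref{thm:gen} also covers, for example, scalar conductivities with modulus $(t\log(e/t))^{1/2}$.

Finally, the doubling estimate supplies the a priori hypothesis in the work of Jiang and Wang \cite{JW26}. This extends the bound on the size of the critical set in \cite[Theorem 1.2]{Jez25}, and gives its analogue for nodal sets.

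\begin{cor}\label{cor:crit}
In Theorem \ref{thm:main}, suppose also that $\omega$ is Dini and $u$ is nonconstant. Then $\{u=0\}$ has locally finite $\mathcal H^{n-1}$ measure, and $\{\nabla u=0\}$ has locally finite $(n-2)$-dimensional upper Minkowski content.
\end{cor}

\subsection{Discussion of the main results and outline of the paper}

Jeznach smooths $A$ at scale $r/N$, where $N$ is the frequency in $B_r$, and finds that $\log N$ grows at a rate at most $C\phi(r/N)$ as $r$ decreases. The scale $r/N$ tends to zero even when $N$ stays bounded, and \eqref{eqn:extra} is needed to separate the two variables.

We avoid this by using two Carleman estimates in turn. The first has a convex weight whose slope $\tau$ plays the role of the frequency, and it lets $\tau$ grow as $r$ decreases. The second has a constant slope and relies on the gaps between the degrees of spherical harmonics. It shows that the frequency stops growing for good once $\tau\omega(r)$ is small. Until that moment, our smoothing scale $\rho$ satisfies $\omega(\rho)\gtrsim1/\tau$. It is therefore bounded below \emph{in terms of $\tau$ alone}, the variables separate, and the Osgood integral appears (Lemma \ref{lem:ode}).

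Several ingredients come from earlier work. Smoothing at a frequency-dependent scale goes back to \cite{CDS79} and is the basis of \cite{Jez25}. Weights adapted to a modulus of continuity are due to Tarama \cite{Tar97}; see also \cite{DP05}. The use of convexity and of spectral gaps in Carleman estimates is classical \cite{Hor83,JK85,KT01}. Dividing by a scalar coefficient smoothed at scale $|x|/\tau$, and estimating the error in a negative norm, is the method of \cite{Liu26}. The examples in Theorem \ref{thm:sharp} use the mode switching of Pli\'s, Miller and Mandache.

One question about scalar coefficients is left open. One version of \cite{CJLT26} reports that, for $n\ge3$ and scalar conductivities with concave modulus $\sigma$, the \emph{weak} property is characterized by $\int_0^1\sigma^{-2}=\infty$. We have not seen the proof and do not use this result. Theorem \ref{thm:gen} gives the \emph{strong} property under that condition when $\sigma(t)^2/t$ is nonincreasing. We do not know whether this monotonicity can be dropped.

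\subsection{Conventions and organization of the paper}

We take $n\ge2$, and all functions are real valued. A symmetric matrix $G$ is uniformly elliptic with constant $\lambda$ if $\lambda I\le G\le\lambda^{-1}I$. Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $n,\lambda,L$ unless stated otherwise. Section \ref{sec:upper} proves Theorems \ref{thm:main} and \ref{thm:gen} and Corollary \ref{cor:crit}. Section \ref{sec:lower} proves Theorem \ref{thm:sharp}. Two elementary lemmas are in the Appendix.

\section{Bounds on the doubling index}\label{sec:upper}

The main result of this section is Theorem \ref{thm:bdd}. We first study the differential equation that defines the Carleman weight, then prove the two Carleman estimates, and then apply them to equations with rough coefficients.

Any modulus $\omega$ is locally Lipschitz on $(0,\infty)$, and the definition gives
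\begin{equation}\label{eqn:mod}
\begin{gathered}
\omega(t)\ge t\quad(t\le1),\qquad \omega(st)\le\max\{1,s\}\,\omega(t),\qquad 0\le t\omega'(t)/\omega(t)\le1,\\
\Theta(bs)\le\Theta(s)+\log b\quad(b\ge1).
\end{gathered}
\end{equation}
We associate with $\omega$ a second function $\sigma$, defined by
\[
\sigma(\rho\,\omega(\rho))=\omega(\rho),\qquad\rho\ge0 .
\]

\begin{prop}\label{prop:mod}
Both $\sigma$ and $\sigma^2$ are moduli. If $\epsilon=\rho\,\omega(\rho)>0$, then
\begin{equation}\label{eqn:sigma}
\rho=\epsilon/\sigma(\epsilon),\qquad\sigma(\epsilon)^2/\epsilon=\phi(\rho).
\end{equation}
Conversely, every Osgood modulus $\varpi$ equals $\sigma^2$ for some Osgood modulus $\omega\ge\varpi$.
\end{prop}

\begin{proof}
The map $\rho\mapsto\rho\,\omega(\rho)$ is an increasing homeomorphism of $[0,\infty)$. The identities \eqref{eqn:sigma} are immediate, and they show that $\sigma(\epsilon)/\epsilon$ and $\sigma(\epsilon)^2/\epsilon$ are nonincreasing.

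Given $\varpi$, put $\rho=\epsilon/\sqrt{\varpi(\epsilon)}$. By \eqref{eqn:mod}, $\frac12\le d\log\rho/d\log\epsilon\le1$, so we may define $\omega(\rho)=\sqrt{\varpi(\epsilon)}$. Since $\omega(\rho)/\rho=\varpi(\epsilon)/\epsilon$, this is a modulus, and its associated function is $\sigma=\sqrt\varpi$. As $\rho\ge\epsilon$, we have $\varpi(\rho)\le\rho\,\varpi(\epsilon)/\epsilon=\omega(\rho)$. Finally, $d\rho/\omega(\rho)\ge\frac12\,d\epsilon/\varpi(\epsilon)$, so $\omega$ is Osgood.
\end{proof}

From now on in this section $r=e^{-t}$, and a prime on $\tau$, $h$ or $\psi$ means $d/dt$. Given a function $\tau(t)\ge1$, we write
\begin{equation}\label{eqn:scales}
\epsilon=r/\tau,\qquad q=\tau\sigma(\epsilon),\qquad\rho=\epsilon/\sigma(\epsilon)=r/q .
\end{equation}
For $r\le1$, Proposition \ref{prop:mod} and \eqref{eqn:mod} give
\begin{equation}\label{eqn:q}
\omega(\rho)=\sigma(\epsilon)=q/\tau,\qquad r\phi(\rho)=q^2/\tau,\qquad\sqrt{r\tau}\le q\le\tau .
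\end{equation}
The next lemma is where the Osgood condition is used.

\begin{lemma}\label{lem:ode}
Let $\omega$ be Osgood, $0<\delta<1$ and $\Lambda,\tau_0\ge1$. Let $\tau$ solve
\[
\tau'=\Lambda q^2,\qquad\tau(0)=\tau_0 .
\]
Then there is a first time $T\in(0,\infty)$ at which $q=\delta$, and
\[
\Theta(\tau(T))\le\Theta(\tau_0)+\Lambda+1+\log(1/\delta).
\]
\end{lemma}

\begin{proof}
The right side of the equation is locally Lipschitz in $(t,\tau)$, and $q(0)\ge1$. Suppose that the solution exists and satisfies $q\ge\delta$ on $[0,t_1]$. Put $s=\delta/\tau$ and $\omega^{-1}(s)=\min\{y:\omega(y)\ge s\}$. By \eqref{eqn:q} we have $\omega(\rho)\ge s$, so $\rho\ge\omega^{-1}(s)$. Since $\phi$ is nonincreasing,
\[
-\frac1s\frac{ds}{dt}=\frac{\tau'}{\tau}=\Lambda r\phi(\rho)\le\Lambda e^{-t}\frac{s}{\omega^{-1}(s)} .
\]
With $s_0=\delta/\tau_0$ and $s_1=\delta/\tau(t_1)$, this gives $\int_{s_1}^{s_0}\omega^{-1}(s)s^{-2}ds\le\Lambda$.

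Now $\omega^{-1}(s)$ is the measure of $\{y>0:\omega(y)<s\}$, and $\omega(y)\ge y\ge s_1$ for $y\in[s_1,s_0]$. By Tonelli's theorem,
\begin{align*}
\Lambda&\ge\int_0^\infty\Big(\frac1{\max\{\omega(y),s_1\}}-\frac1{s_0}\Big)_+dy\\
&\ge\int_{s_1}^{s_0}\frac{dy}{\omega(y)}-1=\Theta(\tau(t_1)/\delta)-\Theta(\tau_0/\delta)-1 .
\end{align*}
By \eqref{eqn:mod}, the asserted bound holds for $\tau(t_1)$. Since $\Theta$ is unbounded, $\tau$ stays bounded as long as $q\ge\delta$. In particular it does not blow up before $q$ reaches $\delta$. Since $q\le\tau\sigma(e^{-t})$ and $\sigma(0+)=0$, this happens in finite time.
\end{proof}

For the Carleman estimates we use scale-invariant notation. For $x\ne0$, set
\[
r=|x|,\quad\theta=x/r,\quad d\nu=r^{-n}dx,\quad D=r\nabla,\quad\Div Y=r^n\divv(r^{1-n}Y).
\]
Then $-\Div$ is the adjoint of $D$ with respect to $d\nu$, and
\begin{equation}\label{eqn:calc}
Dt=-\theta,\qquad\Div\theta=0,\qquad r^2\divv(Y/r)=\Div Y+(n-2)\theta\cdot Y .
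\end{equation}
Integrals without a displayed measure are taken with respect to $d\nu$.

\begin{lemma}\label{lem:convex}
There is $\kappa=\kappa(n,\lambda)\in(0,1)$ with the following property. Let $\mathcal A=\{r_1<r<1\}$ with $0<r_1\le1/32$. Let $\tau\ge1$ and $h>0$ be Lipschitz functions of $t\in[0,\log(1/r_1)]$, and let $\psi'=\tau$. Let $\ol G$ be Lipschitz, symmetric and uniformly elliptic with constant $\lambda$ in $\mathcal A$. Assume that
\begin{equation}\label{eqn:weight}
\tau'=h\tau,\qquad h\le\kappa\tau,\qquad|h'|\le\tau h,\qquad|\ol G-I|+|D\ol G|\le\kappa h .
\end{equation}
If $w\in H^1$ and $f,F\in L^2$ are supported in $\{2r_1\le r\le3/4\}$ and $\Div(\ol GDw)=f+\Div F$, then
\begin{equation}\label{eqn:carleman}
\int he^{2\psi}\big(\tau^2w^2+|Dw|^2\big)\le C(n,\lambda)\int\tau^{-1}e^{2\psi}\big(f^2+\tau^2|F|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\mu=\ol G\theta\cdot\theta$ and $\beta=\ol Gx/\mu$, and define
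\begin{gather*}
Xv=\beta\cdot\nabla v=\mu^{-1}\ol G\theta\cdot Dv,\qquad Qv=\Div(\ol GDv)+2\tau\mu Xv+\tau^2\mu v,\\
\mathcal E(v)=\int h\big(\tau^2v^2+|Dv|^2\big).
\end{gather*}
By \eqref{eqn:calc} and \eqref{eqn:weight},
\[
\beta\cdot\nabla r=r,\qquad\nabla\beta=I+O(\kappa h),\qquad\Div(\ol G\theta)=O(\kappa h).
\]

\emph{Step 1.} We show that, for $v\in H^2$ with compact support in $\mathcal A$,
\begin{equation}\label{eqn:L2}
\mathcal E(v)\lesssim\int\tau^{-1}(Qv)^2 .
\end{equation}
By density we may take $v$ smooth. With $B=r^{2-n}\ol G$, the Rellich identity reads
\begin{multline*}
\divv\big(2(Xv)B\nabla v-(B\nabla v\cdot\nabla v)\beta\big)=2(Xv)\divv(B\nabla v)\\
+2\sum_{i,j,k}(\partial_i\beta_k)B_{ij}\,\partial_jv\,\partial_kv-(\divv\beta)B\nabla v\cdot\nabla v-\big((\beta\cdot\nabla)B\big)\nabla v\cdot\nabla v .
\end{multline*}
Up to errors $O(\kappa h)r^{2-n}|\nabla v|^2$, the three terms on the second line are $2$, $-n$ and $n-2$ times $B\nabla v\cdot\nabla v$. These cancel, so
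\[
\Big|\int\Div(\ol GDv)\,Xv\Big|\lesssim\kappa\,\mathcal E(v).
\]
Also,
\[
\int\tau^2\mu\,v\,Xv=-\frac12\int\Div(\tau^2\ol G\theta)v^2=\int\big(\mu+O(\kappa)\big)h\tau^2v^2 .
\]
Therefore
\[
2\int\tau\mu(Xv)^2+\int\mu h\tau^2v^2\le\int|Qv|\,|Xv|+C\kappa\,\mathcal E(v),
\]
and Young's inequality gives
\begin{equation}\label{eqn:zero}
\int h\tau^2v^2\lesssim\int\tau^{-1}(Qv)^2+\kappa\,\mathcal E(v).
\end{equation}
Next, multiplying $Qv$ by $hv$ and integrating gives
\[
\int h\,\ol GDv\cdot Dv=-\int hv\,Qv+\int(h'+2h\tau)\,v\,\ol G\theta\cdot Dv+\int\mu h\tau^2v^2 .
\]
Since $|h'|\le\tau h$ and $h\le\tau$, it follows that $\int h|Dv|^2\lesssim\int h\tau^2v^2+\int\tau^{-1}(Qv)^2$. Together with \eqref{eqn:zero}, this proves \eqref{eqn:L2} for small $\kappa$.

\emph{Step 2.} Let $v=e^\psi w$ and $\Phi=e^\psi F$. Since $Dw=e^{-\psi}(Dv+\tau v\theta)$, the equation becomes
\[
Qv=g+\Div\Phi,\qquad g=e^\psi f+\tau\theta\cdot\Phi-\Div(\tau\ol G\theta)v .
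\]
Here $|\Div(\tau\ol G\theta)|\lesssim\tau h$. Denoting the integral on the right of \eqref{eqn:carleman} by $\mathcal R$, we get
\[
\int\tau^{-1}g^2\lesssim\mathcal R+\kappa\,\mathcal E(v).
\]
To remove $\Div\Phi$, let $z\in H_0^1(\mathcal A)$ be the solution of
\[
\int\tau\big(\ol GDz\cdot D\zeta+\tau^2z\zeta\big)=\int\tau\,\Phi\cdot D\zeta\qquad\text{for all }\zeta\in H_0^1(\mathcal A).
\]
Taking $\zeta=z$ gives $\int\tau(\tau^2z^2+|Dz|^2)\lesssim\mathcal R$. The equation for $z$ can be written as
\[
\Div(\ol GDz)=\Div\Phi+\tau^2z+h\,\theta\cdot(\ol GDz-\Phi).
\]
Choose $\chi\in C_c^\infty(\mathcal A)$ equal to $1$ near $\{2r_1\le r\le3/4\}$, with $|\chi|+|D\chi|+|D^2\chi|\lesssim1$. Then $\chi\Div\Phi=\Div\Phi$. Since $|D\ol G|\le h\le\tau$,
\[
|Q(\chi z)-\Div\Phi|\lesssim\tau\big(|\Phi|+|Dz|+\tau|z|\big).
\]
Thus $\tilde v=v-\chi z$ has compact support in $\mathcal A$, and $\int\tau^{-1}(Q\tilde v)^2\lesssim\mathcal R+\kappa\,\mathcal E(v)$. As $\ol G$ is Lipschitz, interior regularity gives $\tilde v\in H^2$, so \eqref{eqn:L2} applies to $\tilde v$. Moreover $\mathcal E(\chi z)\lesssim\mathcal R$, because $h\le\tau$. Hence $\mathcal E(v)\lesssim\mathcal R+\kappa\,\mathcal E(v)$. For small $\kappa$ this gives $\mathcal E(v)\lesssim\mathcal R$, which implies \eqref{eqn:carleman}.
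\end{proof}

For the Laplacian, the spectral gap can replace the convexity of the weight.

\begin{lemma}\label{lem:gap}
Let $\tau\ge1$ be a constant in $\N+\frac12$. If $w\in H^1$ and $f,F\in L^2$ have compact support in $\R^n\setminus\{0\}$ and $r^2\Delta w=f+\Div F$, then \eqref{eqn:carleman} holds with $\psi=\tau t$ and $h=1/\tau$.
\end{lemma}

\begin{proof}
In the coordinates $(t,\theta)\in\R\times S^{n-1}$ we have $d\nu=dt\,d\theta$ and $r^2\Delta=\partial_t^2-(n-2)\partial_t+\Delta_\theta$. Take the Fourier transform in $t$, with dual variable $\xi$, and expand in spherical harmonics of degree $k$. Then $P=e^{\tau t}r^2\Delta e^{-\tau t}$ is multiplication by
\[
p=(i\xi-\tau+k)(i\xi-\tau-k-n+2).
\]
The norm $\|v\|_\tau=(\int\tau^2v^2+|Dv|^2)^{1/2}$ corresponds to the multiplier $b=(\tau^2+\xi^2+k(k+n-2))^{1/2}$, and its dual norm $\|\cdot\|_\tau^*$ to $b^{-1}$. The second factor of $p$ has modulus $\gtrsim b$. The first has modulus at least $\frac12$, so
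\[
b\lesssim\tau+|i\xi-\tau+k|\lesssim\tau|i\xi-\tau+k| .
\]
Hence $b^2\lesssim\tau|p|$, that is, $\|v\|_\tau\lesssim\tau\|Pv\|_\tau^*$. For $v=e^{\tau t}w$ and $\Phi=e^{\tau t}F$ we have $Pv=e^{\tau t}f+\tau\theta\cdot\Phi+\Div\Phi$. Therefore
\[
\|v\|_\tau\lesssim\|e^{\tau t}f\|_{L^2(\nu)}+\tau\|\Phi\|_{L^2(\nu)} .
\]
Square this and divide by $\tau$.
\end{proof}

We now turn to rough coefficients. The next three statements assume the following.
\begin{enumerate}[({A}1)]
\item $\omega$ is an Osgood modulus, and $\sigma$ is its associated function.
\item The coefficients satisfy \eqref{eqn:struct} in $B_1$, and $G(0)=I$.
\item $|G(x)-G(y)|\le L\omega(|x-y|)$ and $|a(x)-a(y)|+|K(x)-K(y)|\le L\sigma(|x-y|)$.
\item $u\in H^1(B_1)$ solves \eqref{eqn:gen}, and $u\not\equiv0$ in $B_{1/2}$.
\end{enumerate}
Extend $a,G,K$ to $\ol{B_1}$ by continuity, and then to $\R^n$ by composing with the nearest point projection onto $\ol{B_1}$. This preserves (A3) and the bounds on $a,G,K$ in \eqref{eqn:struct}.

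\begin{lemma}\label{lem:approx}
Assume {\rm(A1)--(A4)}. On an annulus in $B_1$ centered at $0$, let $\tau\ge1$ be a Lipschitz function of $t$ with $0\le\tau'\le\tau^2$, and let $\ol G$ satisfy $|G-\ol G|\le L\sigma(\epsilon)$. Let $\chi$ be smooth with compact support in the annulus, and put $w=\chi u$. Then $r^2\divv(\ol G\nabla w)=f+\Div F$, where
\begin{equation}\label{eqn:errors}
|f|+\tau|F|\lesssim q\big(\tau|w|+|Dw|\big)+\big(\tau|u|+|Du|\big)|D\chi| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ol a$ and $\ol K$ be the mollifications of $a$ and $K$ at the variable scale $\epsilon(x)$, as in Lemma \ref{lem:moll}. Since $|\nabla\epsilon|=(1+\tau'/\tau)/\tau\le2$,
\[
|a-\ol a|+|K-\ol K|\lesssim\sigma(\epsilon),\qquad|\nabla\ol a|+|\nabla\ol K|\lesssim\sigma(\epsilon)/\epsilon=q/r .
\]
Consequently $A/\ol a=\ol G+\ol K/\ol a+E$ with $|E|\lesssim\sigma(\epsilon)=q/\tau$.

Put $F_0=uA\nabla\chi$. Equation \eqref{eqn:gen} gives $\divv(A\nabla w-F_0)=f_0$, where
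\[
f_0=A\nabla u\cdot\nabla\chi+uW\cdot\nabla\chi-W\cdot\nabla w-Vw .
\]
Dividing by the Lipschitz function $\ol a$, we get
\[
\divv\big(\ol a^{-1}(A\nabla w-F_0)\big)=\ol a^{-1}f_0-\ol a^{-2}\nabla\ol a\cdot(A\nabla w-F_0).
\]
By antisymmetry, $\divv(\ol a^{-1}\ol K\nabla w)=\sum_{i,j}\partial_i(\ol K_{ij}/\ol a)\,\partial_jw$. Therefore $\divv(\ol G\nabla w)=f_1+\divv F_1$, where
\[
F_1=F_0/\ol a-E\nabla w,\qquad|f_1|\lesssim|f_0|+(q/r)\big(|\nabla w|+|F_0|\big).
\]
Following \eqref{eqn:calc}, set $F=rF_1$ and $f=r^2f_1+(n-2)\theta\cdot F$. Since $r\le q\le\tau$ by \eqref{eqn:q}, we obtain \eqref{eqn:errors}.
\end{proof}

Both Carleman estimates will lead to the inequality
\begin{equation}\label{eqn:star}
\int\tau e^{2\psi}\chi^2u^2\le C_1\int\tau^{-1}e^{2\psi}\big(\tau^2u^2+|Du|^2\big)|D\chi|^2,\qquad\psi'=\tau .
\end{equation}
A standard argument converts it into a doubling estimate.

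\begin{lemma}\label{lem:doubling}
Assume {\rm(A1)--(A4)}. There is $C_2=C_2(n,\lambda,L,C_1)\ge1$ with the following property. Let $0<32r_1\le R\le1$, and let $\tau$ be nondecreasing in $t$ on $\{r_1\le r\le R\}$, with
\[
4N_u(R)+C_2\le\tau\le\tau_+<\infty .
\]
If \eqref{eqn:star} holds for all smooth $\chi$ supported in $\{2r_1\le r\le3R/4\}$, then $N_u(r)\le4\tau_+$ for $16r_1\le r\le R$.
\end{lemma}

\begin{proof}
Put $S(r)=\int_{B_r}u^2dx$, $p(r)=\tau e^{2\psi}r^{-n}$ and $\tau_-=4N_u(R)+C_2$. For $r\le\tilde r$,
\begin{equation}\label{eqn:p}
(\tilde r/r)^{2\tau_-}\le p(r)/p(\tilde r)\le\tau_+(\tilde r/r)^{2\tau_++n}.
\end{equation}
Fix $s\in[8r_1,R/4]$. Take $\chi$ equal to $1$ on $\{s/2\le r\le2R/3\}$ and supported in $\{s/4\le r\le3R/4\}$, with $|D\chi|\lesssim1$. By Caccioppoli's inequality, the right side of \eqref{eqn:star} is at most $C\,p(2R/3)S(R)+C\,p(s/4)S(s)$. For $s\le y\le R/2$, split $B_y$ into $B_{s/2}$ and an annulus, and use that $p$ is decreasing. This gives
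\begin{equation}\label{eqn:three}
p(y)S(y)\le C_3\,p(2R/3)S(R)+C_3\,p(s/4)S(s),
\end{equation}
with $C_3=C_3(n,\lambda,L,C_1)$. Since $\log(4/3)>1/4$, for large $C_2$ we have
\[
p(R/2)S(R/2)\ge(4/3)^{2\tau_-}e^{-2N_u(R)}p(2R/3)S(R)\ge2C_3\,p(2R/3)S(R).
\]
So \eqref{eqn:three} with $y=R/2$ yields $p(2R/3)S(R)\le p(s/4)S(s)$. In particular $S(s)>0$. Now \eqref{eqn:three} with $y=2s$, together with \eqref{eqn:p}, gives
\[
S(2s)\le2C_3\,\tau_+8^{2\tau_++n}S(s).
\]
Since $\log8<3$ and $\tau_+\ge C_2$, we get $N_u(2s)\le3\tau_+$ for large $C_2$. This covers the radii in $[16r_1,R/2]$. For $R/2\le r\le R$ we have $N_u(r)\le N_u(R)+N_u(R/2)\le4\tau_+$.
\end{proof}

\begin{thm}\label{thm:bdd}
Assume {\rm(A1)--(A4)}. Then $N_u(r)<\infty$ and $\Theta(N_u(r))\le\Theta(N_u(1))+C$ for all $0<r\le1$, where $C=C(n,\lambda,L)$.
\end{thm}

\begin{proof}
We choose $\delta\in(0,1/18)$ in Step 1 and $\Lambda\ge\delta^{-2}$ in Step 2, both depending only on $n,\lambda,L$.

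\emph{Step 1: constant slope.} Let $\tau\ge1$ be a constant in $\N+\frac12$, and let $R\le1$ satisfy
\begin{equation}\label{eqn:small}
\tau\sigma(R/\tau)\le18\delta .
\end{equation}
We claim that \eqref{eqn:star} holds for all $\chi\in C_c^\infty(B_R\setminus\{0\})$.

In $B_R$ we have $q\le18\delta\le1$, so $\rho=r/q\ge r$. Hence $|G-I|\le L\omega(\rho)=L\sigma(\epsilon)$, and Lemma \ref{lem:approx} applies with $\ol G=I$. Insert \eqref{eqn:errors} into Lemma \ref{lem:gap}. The first term of \eqref{eqn:errors} contributes at most $C\delta^2$ times the left side of \eqref{eqn:carleman}. We fix $\delta$ so small that it can be absorbed. What remains implies \eqref{eqn:star}.

\emph{Step 2: growing slope.} Let $\tau_0\ge1$ satisfy
\begin{equation}\label{eqn:tau0}
\Lambda\sigma(1/\tau_0)\le\kappa .
\end{equation}
Take $\tau$ and $T$ from Lemma \ref{lem:ode}, and put $r_1=e^{-T}$. By \eqref{eqn:q}, $r_1\le\delta^2<1/32$. We claim that \eqref{eqn:star} holds for all smooth $\chi$ supported in $\{2r_1\le r\le3/4\}$.

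We first verify \eqref{eqn:weight} on $[0,T]$, where $q\ge\delta$ and $\epsilon\le1/\tau_0$. We have
\[
h=\tau'/\tau=\Lambda q^2/\tau=\Lambda\tau\sigma(\epsilon)^2\le\kappa\tau .
\]
Since $d\log\epsilon/dt=-(1+h)$ and $\sigma^2$ is a modulus, \eqref{eqn:mod} gives $-1\le h'/h\le h$. Thus $|h'|\le\tau h$.

Let $\ol G$ be the mollification of $G$ at the variable scale $\rho(x)$. Since $0\le d\log\rho/d\log\epsilon\le1$,
\[
|\nabla\rho|\le\frac{\rho(1+h)}r=\frac1q+\Lambda\sigma(\epsilon)\le\frac2\delta .
\]
By Lemma \ref{lem:moll} and \eqref{eqn:q},
\[
|G-\ol G|\le L\omega(\rho)=L\sigma(\epsilon)\le\frac{Lq^2}{\delta\tau},\qquad|D\ol G|\lesssim\frac{r\phi(\rho)}\delta=\frac{q^2}{\delta\tau}.
\]
Also, $|G-I|\le L\omega(q\rho)\le L\max\{1,q\}\,\omega(\rho)\le Lq^2/(\delta\tau)$. Hence $|\ol G-I|+|D\ol G|\lesssim h/(\Lambda\delta)$, and \eqref{eqn:weight} holds if $\Lambda$ is large.

Now apply Lemma \ref{lem:approx}. By \eqref{eqn:calc}, the function $w=\chi u$ satisfies
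\[
\Div(\ol GDw)=f-(n-2)\theta\cdot\ol GDw+\Div F .
\]
Lemma \ref{lem:convex} and \eqref{eqn:errors} therefore give
\begin{multline*}
\int he^{2\psi}\big(\tau^2w^2+|Dw|^2\big)\le C\int\frac{1+q^2}\tau e^{2\psi}\big(\tau^2w^2+|Dw|^2\big)\\
+C\int\tau^{-1}e^{2\psi}\big(\tau^2u^2+|Du|^2\big)|D\chi|^2,
\end{multline*}
with $C$ independent of $\Lambda$ and $\tau_0$. Since $(1+q^2)/\tau\le2h/(\Lambda\delta^2)$, we can fix $\Lambda$ so large that the first term on the right is absorbed. As $h\tau\ge\Lambda\delta^2\ge1$, we obtain \eqref{eqn:star}.

\emph{Step 3: conclusion.} Let $C_1=C_1(n,\lambda,L)$ be valid in both steps, and take $C_2$ from Lemma \ref{lem:doubling}. Put $s_*=\kappa/\Lambda$, choose $\rho_*\in(0,1)$ with $\omega(\rho_*)=s_*$, and set
\[
\tau_*=\frac1{\rho_*s_*},\qquad\tau_0=\max\{4N_u(1)+C_2,\ \tau_*\}.
\]
Then $\sigma(1/\tau_*)=s_*$, so \eqref{eqn:tau0} holds. By \eqref{eqn:mod},
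\[
\Theta(\tau_*)\le\Theta(1/\rho_*)+\log(1/s_*)\le1/s_*+\log(1/s_*).
\]
Thus $\Theta(\tau_0)\le\Theta(N_u(1))+C$. By Lemma \ref{lem:ode}, the number $\tau_1=\tau(T)$ also satisfies $\Theta(\tau_1)\le\Theta(N_u(1))+C$.

Step 2 and Lemma \ref{lem:doubling}, with outer radius $1$, give
\[
N_u(r)\le4\tau_1\qquad\text{for }R:=16r_1\le r\le1 .
\]
Choose $\tau_2\in(\N+\frac12)\cap[17\tau_1,18\tau_1]$. Then $\tau_2\ge4N_u(R)+C_2$, and
\[
\tau_2\,\sigma(R/\tau_2)\le18\tau_1\,\sigma(r_1/\tau_1)=18q(T)=18\delta .
\]
So \eqref{eqn:small} holds for the constant slope $\tau_2$. Step 1 and Lemma \ref{lem:doubling}, with an arbitrarily small inner radius, give $N_u(r)\le4\tau_2\le72\tau_1$ for $0<r\le R$. Since $\Theta(72\tau_1)\le\Theta(\tau_1)+\log72$, the proof is complete.
\end{proof}

If $N_u(r)\le M$ for all $r\le1$, then $\|u\|_{L^2(B_{2^{-j}})}\ge e^{-jM}\|u\|_{L^2(B_1)}$ for all $j$, and so
\begin{equation}\label{eqn:ord}
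\ord_0u\le M/\log2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
By the last part of Proposition \ref{prop:mod}, after replacing $\omega$ by another Osgood modulus and enlarging $L$, we may assume that (A3) holds in $\Omega$. For $x\in\Omega$ let
\[
u_x(y)=u\big(x+R\,G(x)^{1/2}y\big),\qquad y\in B_1,
\]
where $R\le1$ is small enough for this to be defined. One value of $R$ serves for all $x$ in a given compact set. The function $u_x$ solves an equation satisfying (A1)--(A3), with new constants that depend only on $n,\lambda,L$.

If $\ord_xu=\infty$, then Theorem \ref{thm:bdd} and \eqref{eqn:ord} force $u_x\equiv0$ in $B_{1/2}$. So $u$ vanishes in a ball about $x$ whose radius is locally bounded below. The set of points of infinite vanishing order is therefore open and closed in $\Omega$, which proves strong unique continuation.

If $u\not\equiv0$, it follows that $x\mapsto N_{u_x}(1)$ is finite. It is also continuous, hence bounded on compact sets. Theorem \ref{thm:bdd} then bounds $N_{u_x}(r)$ uniformly in $r\le1$. The eccentricity of the ellipsoids is bounded in terms of $\lambda$, so a fixed number of iterations gives the doubling inequality for balls.
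\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:gen}, $u\not\equiv0$ in $B_{1/2}$. Apply Theorem \ref{thm:bdd} with $G=A$, $a=1$ and $K=W=V=0$. Then use \eqref{eqn:ord} and \eqref{eqn:mod}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
We use the following results from \cite[Theorems 1.1 and 1.5]{JW26}. Let $u\not\equiv0$ solve $\divv(A\nabla u)=0$ in $B_4$, with $A$ symmetric, uniformly elliptic and Dini continuous. If $\int_{B_{2r}(x)}u^2dx\le C_u\int_{B_r(x)}u^2dx$ whenever $B_{2r}(x)\subset B_4$, then $\mathcal H^{n-1}(\{u=0\}\cap B_1)<\infty$. If $u$ is nonconstant and the same inequality holds with $u-u(x)$ in place of $u$, then the $s$-neighborhood of $\{\nabla u=0\}$ has volume $O(s^2)$ in $B_1$.

After rescaling a small ball to $B_4$, the first hypothesis follows from Theorem \ref{thm:gen}. For the second, repeat the last paragraph of the proof of that theorem with the nonzero solutions $u_x-u(x)$, which also depend continuously on $x$.
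\end{proof}

\section{Solutions with large vanishing order}\label{sec:lower}

In this section we prove Theorem \ref{thm:sharp}. We raise the frequency of a decaying plane wave in a sequence of thin slabs, and then convert the resulting frequency into a zero at the origin. We work in $\R^3$. For $n>3$, complete $A$ by an identity block and let $u$ be independent of the other variables. Implicit constants in this section are absolute.

\begin{lemma}\label{lem:block}
Let $k$ be sufficiently large. Let $0<\rho\le\eta\le1/2$ satisfy $k\rho\eta\ge2\log k$, and put $\tilde k=(1+\eta)k$. Then there are a smooth symmetric matrix $A$ and a smooth function $u$ on $\R^3$ with $\divv(A\nabla u)=0$ and the following properties.
\begin{enumerate}[\rm(a)]
\item $|A-I|\lesssim\eta$ and $|\nabla A|\lesssim\eta/\rho$, and $A=I$ unless $0<x_1<6\rho$.
\item $u=e^{-kx_1}\cos kx_2$ for $x_1\le0$, and $|u|\le2$ for $x_1\ge0$.
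\item $u=c_0e^{-\tilde k(x_1-6\rho)}\cos\tilde kx_3$ for $x_1\ge6\rho$, with $0<c_0\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s=x_1$, with primes for $d/ds$, and note that $k\rho\ge1$. Fix a smooth nondecreasing function $\zeta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\zeta_j(s)=\zeta(s/\rho-j)$, and define
\begin{gather*}
\gamma=k(1-\eta+2\eta\zeta_5),\qquad g(s)=\exp\Big(-3k\rho-\int_{3\rho}^s\gamma\Big),\\
b=1+\zeta_0\Big(\frac{\gamma^2-\gamma'}{\tilde k^2}-1\Big).
\end{gather*}
The matrix $A_0=\operatorname{diag}(1,1,b)$ satisfies (a). The function $u_1=e^{-ks}\cos kx_2$ solves $\divv(A_0\nabla u_1)=0$ everywhere. Since $g''=(\gamma^2-\gamma')g$, the function $u_2=g(s)\cos\tilde kx_3$ solves the same equation for $s\ge\rho$. Set
\[
u=(1-\zeta_4)u_1+\zeta_1u_2 .
\]
As $g$ is decreasing and $g(0)\le1$, properties (b) and (c) hold.

We have $\divv(A_0\nabla u)=-\divv F$, where
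\[
F=-(\zeta_1''g+2\zeta_1'g')\frac{\sin\tilde kx_3}{\tilde k}\,e_3+(\zeta_4''-2k\zeta_4')e^{-ks}\frac{\sin kx_2}k\,e_2 .
\]
This field is supported in the slabs $\rho\le s\le2\rho$ and $4\rho\le s\le5\rho$. For $s\le5\rho$ we have $g=e^{-ks}e^{\eta k(s-3\rho)}$. Hence $g\le k^{-2}e^{-ks}$ in the first slab, and $e^{-ks}\le k^{-2}g$ in the second.

Let $m=\max\{e^{-ks},g\}$ and $p=\nabla u$. Note that $|\nabla u_1|=ke^{-ks}$ and $|\nabla u_2|\ge kg/2$. So in both slabs, for large $k$,
\[
km\lesssim|p|\lesssim km,\qquad|\nabla p|\lesssim k^2m,\qquad|F|\lesssim m/k,\qquad|\nabla F|\lesssim m .
\]
Define $E=0$ outside the slabs, and inside them let
\[
E=\frac{F\otimes p+p\otimes F}{|p|^2}-\frac{(F\cdot p)\,p\otimes p}{|p|^4}.
\]
This matrix is smooth and symmetric, and $Ep=F$. Moreover $|E|\lesssim k^{-2}\le\eta$ and $|\nabla E|\lesssim k^{-1}\le\eta/\rho$. Thus $A=A_0+E$ has the required properties.
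\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take $c=10^{-3}$. We increase $N_*$ as needed.

\emph{Step 1: raising the frequency.} Starting from $k_0=N$, define
\[
\rho_j\,\omega(\rho_j)=\frac{2\log k_j}{k_j},\qquad\eta_j=\omega(\rho_j),\qquad k_{j+1}=(1+\eta_j)k_j .
\]
For large $N_*$, all the $\eta_j$ are as small as we wish, and $\rho_j\le\eta_j$. Since $\rho_j^2\le2k_j^{-1}\log k_j\le\eta_j^2$, we have $\rho_j\le k_j^{-1/3}$ and $k_j\to\infty$. Let $J$ be the first index with $k_J\ge M$. By \eqref{eqn:mod},
\[
\Theta(k_{j+1}^{1/3})-\Theta(k_j^{1/3})\ge\frac{\log(1+\eta_j)}{3\phi(k_{j+1}^{-1/3})}\ge\frac{\eta_j}{12\phi(k_j^{-1/3})}\ge\frac{\eta_j}{12\phi(\rho_j)}=\frac{\rho_j}{12}.
\]
Summing over $j\le J-2$ and bounding the last term separately, we get
\[
\sum_{j<J}6\rho_j\le72c+6N^{-1/3}<1/8 .
\]
Start with $A=I$ and $u=e^{-N(x_1+1/4)}\cos Nx_2$ for $x_1\le-1/4$. Attach translates of the $J$ blocks given by Lemma \ref{lem:block}, multiplying $u$ by the appropriate constant and exchanging $x_2$ and $x_3$ at each step. The blocks fit in $-1/4\le x_1<-1/8$, and $|u|\le2$ for $x_1\ge-1/4$. After exchanging $x_2$ and $x_3$ if necessary, to the right of the blocks we have
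\[
A=I,\qquad u=c_1e^{-k(x_1+1/8)}\cos kx_2,\qquad k=k_J,\quad0<c_1\le1 .
\]

\emph{Step 2: creating the zero.} Let $d=\lceil k\rceil$, $\alpha=k/d\in[1/2,1]$ and $z=x_1+ix_2$. Fix a smooth nondecreasing function $\chi(x_1)$ equal to $0$ for $x_1\le-1/10$ and to $1$ for $x_1\ge-1/20$. Put
\[
H(z)=e^{-\alpha z}-\chi(x_1).
\]
On $[-1,1]^2$, the Jacobian matrix $\nabla H$ of this planar map has determinant
\[
\alpha^2|e^{-\alpha z}|^2+\alpha\chi'\operatorname{Re}e^{-\alpha z}\ge e^{-2}/4 .
\]
So the matrix $B=\det(\nabla H)\,(\nabla H)^{-1}(\nabla H)^{-T}$ is symmetric, uniformly elliptic and Lipschitz there, with absolute constants. It equals $I$ where $\chi$ is locally constant, because $H$ is holomorphic there. By a local change of variables, $\divv(B\nabla(U\circ H))=0$ for every harmonic function $U$.

In the part of $B_1$ where $x_1\ge-1/8$, redefine
\[
A=\operatorname{diag}(B,1),\qquad u=c_1e^{-k/8}\operatorname{Re}H^d .
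\]
This agrees with the previous definition for $x_1\le-1/10$, so $u$ solves \eqref{eqn:op}. Near the origin, $A=I$ and $H=e^{-\alpha z}-1$ has a simple zero. Hence $\ord_0u=d\ge M$.

\emph{Step 3: estimates.} The contribution of the $j$th block to $A-I$ varies between two points at distance $\ell$ by at most
\[
C\min\{\eta_j,\eta_j\ell/\rho_j\}\le C\omega(\ell).
\]
The same bound $C\omega(\ell)$ holds for the Lipschitz contribution of Step 2. At most two contributions are nonzero at a given pair of points. So $A$ has modulus $L\omega$ with $L$ absolute, and it is uniformly elliptic because the $\eta_j$ are small.

With $y=e^{-\alpha x_1}$, the inequality $2\cos1>1$ gives $|e^{-\alpha z}-1|^2\le y^2-y+1\le\max\{1,y^2\}$. Since $0\le\chi\le1$, convexity gives $|H|\le\max\{1,y\}$. Thus $|u|\le1$ for $x_1\ge-1/8$, and $|u|\le2e^{3N/4}$ in all of $B_1$. On the other hand, $|u|\ge\frac12e^{N/4-1}$ on the ball of radius $\frac1{2N}$ centered at $(-\frac12+\frac1{2N})e_1$, which lies in $B_{1/2}$. Therefore $N_u(1)\le N/2+C(n)\log N\le N$. This proves the first assertion.

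For the second, let $N_0=N_*$ and define $N_{j+1}$ by $\Theta(N_{j+1}^{1/3})=\Theta(N_j^{1/3})+c$. Then $N_j\to\infty$ and $\Theta(N_j)\ge cj$. By the first assertion, $\widetilde\Theta(N_{j+1})\le\widetilde\Theta(N_j)+\widetilde C$. So for $N_j\le s\le N_{j+1}$,
\[
\widetilde\Theta(s)\le\widetilde\Theta(N_0)+(j+1)\widetilde C\le C'(1+\Theta(s)).
\]
For $s\le N_0$ the bound follows from the monotonicity of $\widetilde\Theta$.
\end{proof}

\section{Appendix}

We first record the estimates for mollification at a variable scale. Fix a nonnegative $\chi_0\in C_c^\infty(B_1)$ with integral $1$.

\begin{lemma}\label{lem:moll}
Let $g$ be a scalar or matrix function on $\R^n$ with $|g(x)-g(y)|\le L\varpi(|x-y|)$ for a modulus $\varpi$. Let $\ell$ be a positive Lipschitz function on an open set. Then $\ol g(x)=\int g(x-\ell(x)y)\chi_0(y)\,dy$ is locally Lipschitz there, and
\[
|\ol g-g|\le L\varpi(\ell),\qquad|\nabla\ol g|\le C(n)L\,(1+|\nabla\ell|)\,\varpi(\ell)/\ell .
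\]
Symmetry, antisymmetry and the bounds in \eqref{eqn:struct} pass from $g$ to $\ol g$.
\end{lemma}

\begin{proof}
The first estimate and the last assertion hold because $\ol g(x)$ is an average of $g$ over $B_{\ell(x)}(x)$. Write $\ol g(x)=\tilde g(x,\ell(x))$, where $\tilde g(\cdot,s)=g*s^{-n}\chi_0(\cdot/s)$. The derivatives of this kernel in $x$ and in $s$ are supported in $B_s$, have integral zero, and have $L^1$ norm at most $C/s$. Hence $|\nabla_{x,s}\tilde g|\le CL\varpi(s)/s$. Now apply the chain rule.
\end{proof}

The second lemma compares our doubling index with the frequency used in \cite{Jez25}. Up to constants depending on $\lambda$, that frequency at radius $1$ is the quotient $\int_{B_1}|\nabla u|^2\big/\int_{\partial B_1}u^2$, with Lebesgue and surface measure.

\begin{lemma}\label{lem:almgren}
In Theorem \ref{thm:main}, $N_u(1)$ is bounded in terms of $n,\lambda,L,\omega$ and any upper bound for this quotient.
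\end{lemma}

\begin{proof}
Otherwise there are matrices $A_j$ and solutions $u_j$, bounded in $H^1(B_1)$, with $\|u_j\|_{L^2(\partial B_1)}=1$ and $\|u_j\|_{L^2(B_{1/2})}\to0$. Along a subsequence, $A_j$ converges uniformly, while $u_j$ converges weakly in $H^1(B_1)$ and strongly in $L^2(B_1)$ and $L^2(\partial B_1)$. The limit solves an equation of the same class, has nonzero trace, and vanishes in $B_{1/2}$. This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{CJLT26}

\bibitem[AKS62]{AKS62} N.~Aronszajn, A.~Krzywicki, and J.~Szarski. A unique continuation theorem for exterior differential forms on Riemannian manifolds. \emph{Ark. Mat.}, 4:417--453, 1962.

\bibitem[BN55]{BN55} L.~Bers and L.~Nirenberg. On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications. In \emph{Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali, Trieste, 1954}, pages 111--140. Cremonese, Rome, 1955.

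\bibitem[CDS79]{CDS79} F.~Colombini, E.~De~Giorgi, and S.~Spagnolo. Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 6:511--559, 1979.

\bibitem[CJLT26]{CJLT26} L.~Chen, Y.~Jiang, H.~Liu, and L.~Tao. Revisiting the borderline between visibility and invisibility in the Calder\'on problem. Preprint, arXiv:2612.17170, 2026.

\bibitem[DP05]{DP05} D.~Del~Santo and M.~Prizzi. Backward uniqueness for parabolic operators whose coefficients are non-Lipschitz continuous in time. \emph{J. Math. Pures Appl. (9)}, 84:471--491, 2005.

\bibitem[GL86]{GL86} N.~Garofalo and F.-H.~Lin. Monotonicity properties of variational integrals, $A_p$ weights and unique continuation. \emph{Indiana Univ. Math. J.}, 35:245--268, 1986.

\bibitem[H\"or83]{Hor83} L.~H\"ormander. Uniqueness theorems for second order elliptic differential equations. \emph{Comm. Partial Differential Equations}, 8:21--64, 1983.

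\bibitem[Jez25]{Jez25} C.~Jeznach. Elliptic unique continuation below the Lipschitz threshold. Preprint, arXiv:2507.23614 (revised version), 2025.

\bibitem[JK85]{JK85} D.~Jerison and C.~E.~Kenig. Unique continuation and absence of positive eigenvalues for Schr\"odinger operators. \emph{Ann. of Math. (2)}, 121:463--494, 1985.

\bibitem[JW26]{JW26} W.~Jiang and J.~Wang. Geometric sets of elliptic equations with Dini coefficients. Preprint, arXiv:2609.17224, 2026.

\bibitem[KT01]{KT01} H.~Koch and D.~Tataru. Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients. \emph{Comm. Pure Appl. Math.}, 54:339--360, 2001.

\bibitem[Liu26]{Liu26} M.~Liu. Boundary measurements and unique continuation for scalar H\"older conductivities. Preprint, arXiv:2612.10207, 2026.

\bibitem[Man98]{Man98} N.~Mandache. On a counterexample concerning unique continuation for elliptic equations in divergence form. \emph{Math. Phys. Anal. Geom.}, 1:273--292, 1998.

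\bibitem[Mil74]{Mil74} K.~Miller. Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients. \emph{Arch. Rational Mech. Anal.}, 54:105--117, 1974.

\bibitem[Pli63]{Pli63} A.~Pli\'s. On non-uniqueness in Cauchy problem for an elliptic second order differential equation. \emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.}, 11:95--100, 1963.

\bibitem[Sch98]{Sch98} F.~Schulz. On the unique continuation property of elliptic divergence form equations in the plane. \emph{Math. Z.}, 228:201--206, 1998.

\bibitem[Tar97]{Tar97} S.~Tarama. Local uniqueness in the Cauchy problem for second order elliptic equations with non-Lipschitzian coefficients. \emph{Publ. Res. Inst. Math. Sci.}, 33:167--188, 1997.

\end{thebibliography}

\end{document}
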